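\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newcommand{\moniker}[1]{{\em (#1)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\NN{\mathbf{N}}
\def\eps{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Scaling Limits of Abelian Networks]{Stochastic Abelian Networks. Scaling Limits and Universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a periodic network of finite abelian processors and coin flips on $\Z^d$, $d\geq 2$, which is irreducible, conserves mass and has no drift. We show that when $n$ letters are input at the origin of a domain of volume proportional to $n$, the odometer has a deterministic scaling limit. The limit solves an elliptic obstacle problem. We then prove a universality theorem: if the coin flips change even one polynomial toppling invariant, then the elliptic operator is linear. In that case a pile of positive density converges to a uniform ellipsoid. As an application, an arbitrarily small amount of noise turns the fractal limit of the abelian sandpile into a ball.
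\end{abstract}

\maketitle

\section{Introduction}

Put $n$ chips at the origin of $\Z^d$ and let them spread by a local rule. For internal DLA \cite{LBG92} and rotor aggregation \cite{LP09} the result is asymptotically a ball. For the abelian sandpile it is an intricate pattern, whose scaling limit was constructed by Pegden and Smart \cite{PS13}. For stochastic sandpiles and activated random walk a ball is again expected \cite{LS24}. Bond and Levine \cite{BL16}, building on Dhar \cite{Dha99a}, placed all of these rules in the class of \emph{abelian networks}. They proved a least action principle for the class, and left the theory of its stochastic members for later work.

Two questions about this class suggest themselves. Does an abelian network always have a scaling limit? And which feature of the local rule causes the limit to forget the lattice? We answer both for periodic, irreducible, finite-state networks that conserve mass and have no drift, in every dimension $d\geq2$. Every such network has a deterministic scaling limit (Theorem~\ref{t.limit}). The limit is that of a linear equation as soon as the randomness destroys a single polynomial conservation law (Theorem~\ref{t.universal}).

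The closest earlier results are the theorem of Pegden and Smart and its extension by Bou-Rabee \cite{Bou21} to random initial states. Both concern a deterministic toppling rule, and both use the fact that adding an integer affine function to an odometer does not change the configuration. Random topplings break this symmetry. For activated random walk the ball conjecture has been proved on $\Z$ \cite{HJJ24,For25}, by methods special to one dimension.

The definitions and theorems are in \textsection\ref{s.definition}, and examples follow in \textsection\ref{s.examples}. In \textsection\ref{s.linear} we obtain subsequential limits. The main new step is \textsection\ref{s.forget}, where we show that the network forgets its past coin flips (Lemma~\ref{l.forget}); this restores the broken symmetry in a statistical form. In \textsection\ref{s.hessians} we deduce that each Hessian is either almost always or almost never attainable by an odometer. The proofs are completed in \textsection\ref{s.proofs}.

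\section{Definition of a diffusive network}
\label{s.definition}

Fix $d\geq 2$. Each site of $\Z^d$ carries a copy of the same finite collection of processors, with the same initial states, and messages travel a bounded distance. Thus the set of letters is $X=\Z^d\times\mathcal A$ for a finite set $\mathcal A$. We write $\bar x\in\Z^d$ for the location of a letter $x$, and identify a subset of $\R^d$ with the set of letters located in it. For $U\subset X$, let $\partial U$ be the set of letters outside $U$ within message range of $U$, and let $U^+=U\cup\partial U$.

Each processor is of one of two kinds.
\begin{enumerate}
\item A \emph{finite abelian processor} in the sense of \cite{BL16}: a finite automaton whose state, and the number of letters of each type it has sent, depend only on the number of letters of each type it has read.
\item A \emph{coin}, which has a single input letter $y$. Each time it reads $y$ it flips a fair coin, and sends a fixed multiset $y^+$ of letters on heads and a fixed multiset $y^-$ on tails. All flips are independent.
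\end{enumerate}
Given the flips, this is an abelian network. For a coin $y$ let $g_y=(y^+-y^-)/2\in\R^X$, and let $S_y(t)$ be the number of heads minus the number of tails in its first $t$ flips. For $u\in\N^X$, let $\NN(u)\in\N^X$ count the letters produced when each letter $x$ is processed $u_x$ times. The function $\NN$ is nondecreasing.

\begin{lemma}\label{l.structure}
\moniker{Linear Plus Periodic}
There is a nonnegative, rational, translation invariant matrix $P$ such that, with $L=I-P$,
\begin{equation}\label{e.structure}
\NN(u)-u=-Lu+gS(u)+e(u),\qquad gS(u):=\sum_y g_yS_y(u_y).
\end{equation}
Here $e$ is deterministic, local and uniformly bounded. For some even $M$, it is unchanged by adding $M$ to any coordinate of $u$ that is at least $M$.
\end{lemma}

\begin{proof}
For a coin take the column $P_y=(y^++y^-)/2$. For a finite processor we recall the argument of \cite{HLW19}. Choose $M$ so that the $M$th power of each transition map $t_a$ is idempotent. After $a$ has been read $M$ times, the state $q$ is fixed by $t_a^M$. Comparing the words $a^Mb$ and $ba^M$ shows that $a^M$ has the same output from $q$ as from $t_bq$. Any two input vectors have a common upper bound, so this output does not depend on $q$. Call it $MP_a$.
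\end{proof}

For a translation invariant matrix such as $P$, let $\hat P(\theta)$ denote its Fourier transform, an $\mathcal A\times\mathcal A$ matrix.

\begin{definition}\label{d.diffusive}
(Diffusive Network)
The network is \emph{diffusive} if it has the following three properties.
\begin{enumerate}[(a)]
\item It is \textbf{irreducible}: the matrix $P$ is irreducible on $X$.
\item It is \textbf{conservative}: there is a translation invariant \emph{mass} $\pi:X\to(0,\infty)$ with $\pi^TL=0$ and $\pi\cdot g_y=0$ for every coin $y$.
\item It is \textbf{centered}: the eigenvalue $\lambda(\theta)$ of $\hat P(\theta)$ with $\lambda(0)=1$ has $\nabla\lambda(0)=0$.
\end{enumerate}
\end{definition}

All networks below are diffusive. Fix a letter $o$ at the origin. Let $r>0$ be the translation invariant vector with $Lr=0$, and normalize so that $\pi_o=1$ and $\sum_{a\in\mathcal A}\pi_ar_a=1$. The matrix $P_{xy}r_y/r_x$ defines an irreducible periodic random walk with no drift. Hence $\lambda(\theta)=1-\theta\cdot\Sigma\theta+O(|\theta|^3)$ for a positive definite matrix $\Sigma$. We write $\Delta_\Sigma=\tr(\Sigma D^2)$.

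An execution is \emph{legal} if it processes only letters that are present. Let $\Omega\subset\R^d$ be open and contain $0$, and put $R=n^{1/d}$. Input $n$ copies of $o$, and never process letters outside $R\Omega$. The \emph{odometer} $u_n(x)$ is the supremum over legal executions of the number of times $x$ is processed. The \emph{stored mass} $s_n(z)$ is the mass processed at site $z$ minus the mass sent from $z$. We say that $u_n$ has \emph{scaling limit} $v$ if for each compact $\mathcal K\subset\Omega\setminus\{0\}$
\[
\max_{\bar x\in R\mathcal K}\Big|\frac{u_n(x)}{r_xR^2}-v(\bar x/R)\Big|\to0\quad\text{in probability.}
\]

\begin{theorem}\label{t.limit}
\moniker{Diffusive Networks Have Scaling Limits}
Each diffusive network has a closed set $\Gamma$ of symmetric $d\times d$ matrices with the following property. For every bounded convex open $\Omega\ni0$, the odometer has scaling limit
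\begin{equation}\label{e.obstacle}
v=\min\{w\geq0 \,:\, \Delta_\Sigma w+\delta_0\in L^\infty(\Omega)\text{ and } D^2w\in\Gamma\text{ a.e.}\},
\end{equation}
and $s_n(\lfloor R\,\cdot\rfloor)\to\Delta_\Sigma v+\delta_0$ weakly in $\Omega$, in probability. If $\Gamma$ contains a positive definite matrix, then the same holds for $\Omega=\R^d$, and $v$ has compact support.
\end{theorem}

A \emph{polynomial invariant} is a function $h:X\to\R$ with $h^TL=0$ that is a polynomial in the location for each letter type. These are analogues of the toppling invariants of \cite{DRSV95}. Mass and center of mass are the first examples.

\begin{definition}\label{d.noisy}
(Noisy Network)
The network is \emph{noisy} if $h\cdot g_y\neq0$ for some polynomial invariant $h$ and some coin $y$.
\end{definition}

\begin{theorem}\label{t.universal}
\moniker{Noise Implies Universality}
For a noisy diffusive network there is a number $\rho$ such that $\Gamma=\{A:\tr(\Sigma A)\leq\rho\}$. In every bounded convex $\Omega$ the stored mass converges to $\rho1_{\{v>0\}}$. If $\rho>0$, then for $\Omega=\R^d$ it converges to $\rho1_E$, where $E$ is the ellipsoid $\{x\cdot\Sigma^{-1}x<c\}$ of volume $1/\rho$.
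\end{theorem}

Two remarks on the scope of these statements are in order. \smallskip

1. A network with a larger period is covered by treating a period cell as one site. \smallskip

2. By rejection sampling, finitely many coins make a \emph{die} with any rational probabilities. We do not treat irrational probabilities, and all probabilities in \textsection\ref{s.examples} are rational.

\section{Examples}
\label{s.examples}

\subsection{Deterministic networks}
For the abelian sandpile, Theorem~\ref{t.limit} is the theorem of Pegden and Smart \cite{PS13}. On $\Z^2$ the set $\Gamma$ is a union of cones over an Apollonian circle packing \cite{LPS17}, so Theorem~\ref{t.universal} fails without noise. Theorem~\ref{t.limit} also applies to sandpiles on periodic directed graphs, to the height arrow model and to the abelian mobile agents of \cite{BL16}, whenever they are irreducible and centered.

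\subsection{Stochastic sandpiles}
Suppose that a site with at least $k$ chips sends $k$ chips to random nearby sites. The $k$ displacements may have any joint law, provided their sum has mean zero and a chip can get from any site to any other. This rule is a $k$-state processor followed by a die. The matrix $\Sigma$ is proportional to the covariance of the displacement of a random one of the $k$ chips.

In the abelian Manna model \cite{Dha99b}, two chips take independent steps. The invariant $z_1$ shows that it is noisy. If instead the two chips move in opposite directions along a random axis, as in \cite{HL17}, then the center of mass is conserved. The network is still noisy, because of the invariant $z_1^2-z_2^2$. Theorem~\ref{t.universal} applies to both rules. If each site is made to absorb its first chip, then $\rho\geq1$.

\subsection{A noisy abelian sandpile}
Start with no chips. A site with at least $2d$ chips topples by sending one chip to each neighbor. With probability $\eps$ it also sends an extra chip to a uniformly random neighbor, so that its height may drop to $-1$. This rule is a processor with threshold $2d+1$ and initial state $1$, whose last chip goes to a die that usually returns it. At $\eps=0$ it is the abelian sandpile.

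\begin{corollary}
For every $d\geq2$ and rational $0<\eps\leq1$, the rescaled final configuration of $n$ chips started at the origin of $\Z^d$ converges weakly in probability to a constant density on a Euclidean ball.
\end{corollary}

\begin{proof}
The network is noisy and $\Sigma$ is a multiple of the identity, so it suffices to show $\rho>0$. When both ends of an edge topple, the end that finishes first receives a chip after its last toppling. So a large box of toppled sites has average height at least $d-1-o(1)$, and $\rho\geq d-1$.
\end{proof}

\subsection{Random thresholds}
In activated random walk, a site that has received $k\geq1$ particles has sent out $k-\sigma_k$ of them, where the $\sigma_k$ are independent Bernoulli variables of mean $q=a/b$. To build this from our processors, take a die uniform on $\Z/b\Z$. After $j$ rolls let $\sigma_j=1$ if their sum lies in $\{0,\dots,a-1\}$, and $\sigma_j=0$ otherwise. A processor that has read $k$ particles and $j$ outcomes requests a total of
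\[
\lfloor(k+2j+3-\sigma_j)/3\rfloor
\]
rolls. This function is nondecreasing in each input and is linear plus periodic, so a finite abelian processor computes it. Rolling stops at the first $j$ with $k<j+\sigma_j$. If each request after the first also releases a particle to a random neighbor, then $k-\sigma_k$ particles are released.

This network is diffusive and noisy. A visited site retains a particle with probability at least $q$ \cite{ST18}, so $\rho\geq q$. Theorem~\ref{t.universal} therefore gives the ball conjecture of \cite{LS24} in the sense of weak convergence of the sleeping particles. The same device realizes the random thresholds of the Oslo model. That network is not noisy, but Theorem~\ref{t.limit} applies to it.

\section{Linear estimates}
\label{s.linear}

Constants $C,c$ may depend on the network and change from line to line. Inequalities between vectors are coordinatewise. Call $b\in\N^{U^+}$ \emph{complete on $U$} if $\NN(b)\leq b$ on $U$. We need a local form of \cite[Lemma 4.3]{BL16}.

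\begin{lemma}\label{l.leastaction}
\moniker{Least Action}
Let $u$ count the letters processed in a legal execution with no input in $U$. If $b$ is complete on $U$ and $u\leq b$ on $\partial U$, then $u\leq b$ on $U$.
\end{lemma}

\begin{proof}
Just before the count first exceeds $b$ at some $x\in U$, the number of letters $x$ present is at most $\NN(b)_x-b_x\leq0$. So the next move is illegal.
\end{proof}

Regard $L$ as an $\mathcal A\times\mathcal A$ matrix whose entries are convolution operators on $\Z^d$, and set
\[
\mathsf D=\det L,\qquad W=\adj(L)\,g,\qquad\text{so that}\qquad LW=g\mathsf D.
\]
Let $\Phi$ be the fundamental solution of $-\Delta_\Sigma$, with $\Phi(0):=0$.

\begin{lemma}\label{l.green}
\moniker{Green Function}
There is a convolution kernel $H$ with $\mathsf DH=I$ and $|H(z)|\leq C\log(2+|z|)$, such that $G=\adj(L)H$ and $K=WH$ satisfy $LG=I$, $LK=g$, and
\[
|G_{xy}-r_x\pi_y\Phi(\bar x-\bar y)|+|K_{xy}|\leq C(1+|\bar x-\bar y|)^{1-d}.
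\]
\end{lemma}

\begin{proof}
A null vector of $\hat L(\theta)$ gives a harmonic function for the random walk that attains its maximum modulus. By irreducibility this forces $\theta=0$. Since $1$ is a simple eigenvalue of $\hat P(0)$, there is a $\kappa\neq0$ with
\[
\adj\hat L(0)=\kappa\, r\pi^T,\qquad \hat{\mathsf D}(\theta)=\kappa\,\theta\cdot\Sigma\theta+O(|\theta|^3).
\]
Let $H$ be the inverse Fourier transform of $1/\hat{\mathsf D}$, with $e^{i\theta\cdot z}-1$ in place of $e^{i\theta\cdot z}$ if $d=2$. Near $0$, the derivatives of order $i$ of $1/\hat{\mathsf D}-1/(\kappa\,\theta\cdot\Sigma\theta)$ are $O(|\theta|^{-1-i})$. The dyadic piece $|\theta|\asymp2^{-j}$ of this difference contributes $O(2^{-j(d-1)}(1+2^{-j}|z|)^{-d})$. Summing over $j$, and adding a constant to $H$ if $d=2$, gives $H(z)=\Phi(z)/\kappa+O((1+|z|)^{1-d})$. The bound on $G$ follows. The bound on $K=Gg$ follows from it because $\pi\cdot g_y=0$.
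\end{proof}

In particular, sums over a cube of radius $\ell$ satisfy
\begin{equation}\label{e.K}
\sum_y|K_{xy}|\leq C\ell,\qquad \sum_yK_{xy}^2\leq C\log\ell.
\end{equation}

For bounded convex $\Omega\ni0$ let $\mathcal V$ be the set of solutions of $-\Delta_\Sigma v=\delta_0-s$ in $\Omega$ with zero boundary values and $|s|\leq C_0$. Here $C_0$ is a large constant. By elliptic regularity, $\{v-\Phi:v\in\mathcal V\}$ is compact in the uniform norm and bounded in $W^{2,p}_{\rm loc}(\Omega)$ for every $p<\infty$.

\begin{lemma}\label{l.compact}
\moniker{Compactness}
Let $\Lambda=R\Omega$, and fix $B<\infty$ and a compact $\mathcal K\subset\Omega\setminus\{0\}$. Run a legal execution on $\Z^d$ from $n$ letters $o$, choosing each move as a function of the flips seen so far. Let $u$ count the letters processed, and let $\beta=\max_{\partial\Lambda}u/(rR^2)$. With probability tending to $1$, the following hold at all times when $\beta\leq B$.
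\begin{enumerate}[\em (i)]
\item $u\leq R^{d+1}$ on $\Lambda$, and $u/(rR^2)\leq\beta+C_{\mathcal K}$ on $R\mathcal K$, where $C_{\mathcal K}$ does not depend on $B$.
\item If no letters remain in $\Lambda$, then on $R\mathcal K$ the function $u/(rR^2)$ is within $\beta+o(1)$ of $v(\cdot/R)$ for some $v\in\mathcal V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h_x=R^{d+1/2}(1+|\bar x|)^{2-d}$ and $Y=K(S(u)1_{\Lambda^+})$. Each $Y_x$ is a martingale along the execution, with increments $\pm K_{xy}$. Stop when $u$ first exceeds $h$ somewhere in $\Lambda^+$. The sum of the squared increments is then at most $\sum_yK_{xy}^2(h_y+1)\leq Ch_x\log R$. By the exponential martingale inequality, with probability tending to $1$,
\[
|Y_x|\leq h_x^{1/2}\log^2R\quad\text{for all $x\in\Lambda^+$, up to the stopping time.}
\]
This bound is $o(R^2)$ when $|\bar x|\asymp R$.

By \eqref{e.structure} and legality, $w=u-Y-G(n\delta_o+e(u)1_\Lambda)$ satisfies $Lw\leq0$ on $\Lambda$, with equality if no letters remain there. Let $s$ be the bounded function whose value near $z/R$ is $-\sum_{\bar x=z}\pi_xe(u)_x1_\Lambda(x)$. By Lemma~\ref{l.green},
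\begin{equation}\label{e.potential}
\frac{G(n\delta_o+e(u)1_\Lambda)_x}{r_xR^2}-a=(\Phi-\Phi*s)(\bar x/R)+o(1)
\end{equation}
uniformly for $|\bar x|\asymp R$. The number $a$ does not depend on $x$, and is zero unless $d=2$. On all of $\Lambda^+$ the left side is at most $CR^{d-2}(1+|\bar x|)^{2-d}\log R$.

The maximum principle for $w/r$ now gives $u<h$, so the execution is not stopped while $\beta\leq B$. It also gives (i). For (ii), the function $w/r$ is harmonic for a periodic random walk with no drift. By the invariance principle for this walk, and convexity of $\Omega$, discrete harmonic extensions of equicontinuous boundary data converge uniformly to the $\Delta_\Sigma$-harmonic extensions. Apply this to the boundary values of \eqref{e.potential}. We get (ii) with $-\Delta_\Sigma v=\delta_0-s$.
\end{proof}

Taking $\beta=0$, we see that the rescaled odometer has subsequential limits in law, and that they are random elements of $\mathcal V$. The function $s$ in the proof differs from the stored mass by moving a bounded amount of mass a bounded distance from each site. So convergence of the odometer implies the claimed convergence of the stored mass.

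\section{Forgetting the past flips}
\label{s.forget}

Fix a cube $Q=Q(z,\ell)=z+[-\ell,\ell]^d$ and a tolerance $T\in[\ell^{1.9},\ell^2]$. In this section all vectors are restricted to $Q^+$, and all estimates are uniform as $\ell\to\infty$.

We will ask whether some complete function lies near a given surface $v\in\R^{Q^+}$. It is convenient to allow all integer times. So we extend $e$ periodically from $\{u\geq M\}$, and say that $b\in\Z^{Q^+}$ is complete if $Lb\geq gS(b)+e(b)$ on $Q$. For $b\geq M$ this is the earlier definition. Let
\[
\dist_Q(v)=\inf\{\|b-v\|_\infty : b\text{ is complete on }Q\}.
\]

Let $k$ and $\tau$ be vectors of even integers indexed by the coins. Let the $S_y$ be independent simple random walks started from $S_y(\tau_y)=k_y$, and define
\[
f(k,\tau,v)=\EE\,\psi(\dist_Q(v+Z)).
\]
Here $\psi$ equals $1$ on $[0,T]$, equals $0$ on $[2T,\infty)$ and is linear in between. The $Z_x/\ell$ are independent, with a fixed smooth density supported in $[-1,1]$. Only the values of the walks at times within $2T+\ell$ of $v$ matter, so $f$ is defined for $\tau\leq v-2T-\ell$. We have
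\begin{equation}\label{e.sandwich}
\PP(\dist_Q(v)\leq T/2)\leq f\leq\PP(\dist_Q(v)\leq3T),
\qquad \sum_x|\partial_xf|\leq1/T,
\end{equation}
where $\partial_x=\partial/\partial v_x$.

\subsection{Gauges}

A \emph{gauge} is a pair $(w,k')$ with $w\in(M\Z)^X$, $k'$ even, and $Lw=gk'$. If $b$ is complete for the walks $S_y(t)$, then $b+w$ is complete for the walks $S_y(t-w_y)+k'_y$. Hence
\begin{equation}\label{e.gauge}
f(k+k',\tau+w,v+w)=f(k,\tau,v).
\end{equation}
There is an integer $N_0$ such that $(Wm,\mathsf Dm)$ is a gauge whenever $m$ is a function on the coins with values in $N_0\Z$.

The next lemma rests on a loop of two observations. By \eqref{e.gauge}, a change in the starting values $k$ can be traded for a change in the starting times $\tau$. A change in starting time alters only the variance of a walk, so it acts like a small change in $k$ with a random sign. The random signs cancel, and each pass around the loop gains a power of $\ell$.

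\begin{lemma}\label{l.forget}
\moniker{Forgetting}
If $\tau\leq v-4T$, then
\[
|f(k,\tau,v)-f(k',\tau,v)|\leq\frac{C\ell}{T}\,\|k-k'\|_\infty .
\]
\end{lemma}

\begin{proof}
Let $\tau^0$ be $v-3T$ rounded down to even integers, and let $\tau^j=\tau^0-2j\ell$. We evaluate $f$ at $(k,\tau^j,v)$ for $j\geq1$. Let $U_y$, $C_y$ and $V_x$ be the commuting operators that shift $k_y$ by $2$, $\tau_y$ by $-2$ and $v_x$ by $1$. They act trivially for letters outside $Q^+$. The Markov property gives
\begin{equation}\label{e.markov}
C_yf=\tfrac14(U_y+2+U_y^{-1})f.
\end{equation}

\emph{Step 1: High differences are negligible.}
Fix $p=4d+10$. The $i$th difference of the law of a walk of at least $\ell$ steps has total mass $O(\ell^{-i/2})$. The $i$th derivative of the density of $Z_x$ has total mass $O(\ell^{-i})$. So any product of $p$ of the operators $U_y-1$, $C_y-1$, $V_x-1$, together with boundedly many shifts, sends $f$ to $O(\ell^{-p/2})$.

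\emph{Step 2: The logarithm of the gauge identity.}
For a shift $O$ write
\[
\log O=\sum_{1\leq i<p}(-1)^{i-1}(O-1)^i/i .
\]
By Step 1, when applied to $f$, the logarithm of a bounded product of shifts is the sum of their logarithms, up to $O(\ell^{-p/2})$. To the same accuracy $(\log V_x)f=\partial_xf$. Put $\alpha_y=\log U_y$ and $\gamma_y=\log C_y$ for a coin $y$, and $\gamma_x=0$ for other letters. Taking the logarithm of \eqref{e.gauge} for the gauge $N_0(W\delta_y,\mathsf D\delta_y)$ gives
\[
\langle\mathsf D\delta_y,\alpha f\rangle=\langle W\delta_y,\gamma f-2\partial f\rangle+O(\ell^{-p/2}).
\]
Both inner products vanish unless $y$ is within bounded distance of $Q^+$. These relations are linear, so we may combine them with real coefficients. Given a real vector $a$ on the coins of $Q^+$ with $\|a\|_\infty\leq1$, multiply by $(Ha)_y=O(\ell^d\log\ell)$ and sum over $y$. The result is
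\begin{equation}\label{e.trade}
\langle a,\alpha f\rangle=\langle Ka,\gamma f-2\partial f\rangle+O(\ell^{-3}).
\end{equation}

\emph{Step 3: Summation by parts.}
Let $\xi_y$ be independent displacements of walks of $2\ell$ steps, so that $f(k,\tau^{j+1},v)=\EE f(k+\xi,\tau^j,v)$. For $|i|\leq\ell^{3/5}$, a bounded even shift of $i$ changes $\PP(\xi_y=i)$ by a factor $1+O(\ell^{-2/5})$. Hence for a fixed polynomial $B$ and any bounded function $F$,
\begin{equation}\label{e.parts}
\EE\,(B(U_y)F)(k+\xi)=\EE\,\beta(\xi_y)F(k+\xi)+O(e^{-\ell^{1/6}}\|F\|_\infty).
\end{equation}
Here $\beta(i)=B(1)+O(\ell^{-2/5})$ for $|i|\leq\ell^{3/5}$, and $\beta(i)=0$ otherwise. Taking $F=1$ shows that $\EE\beta(\xi_y)=B(1)+O(e^{-\ell^{1/6}})$.

\emph{Step 4: Contraction.}
Let $\Theta_j=\sup_k\sum_y|\gamma_yf(k,\tau^j,v)|$. The function $\log\frac14(U+2+U^{-1})$ has a double zero at $U=1$. So \eqref{e.markov} gives $\gamma_yf=B(U_y)\alpha_yf+O(\ell^{-p/2})$ for a polynomial $B$ with $B(1)=0$. Choose any signs $\varsigma_y$, and put $a_y=\varsigma_y\beta(\xi_y)$. By \eqref{e.parts}, \eqref{e.trade} and \eqref{e.sandwich},
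\begin{align*}
\sum_y\varsigma_y\gamma_yf(k,\tau^{j+1},v)
&=\EE\langle a,\alpha f(k+\xi,\tau^j,v)\rangle+O(\ell^{-3})\\
&\leq(\Theta_j+2/T)\,\EE\|Ka\|_\infty+O(\ell^{-3}).
\end{align*}
The $a_y$ are independent, are $O(\ell^{-2/5})$, and have negligible means. Hoeffding's inequality and \eqref{e.K} give $\EE\|Ka\|_\infty\leq C\ell^{-2/5}\log\ell\leq\ell^{-1/3}$. Therefore
\[
\Theta_{j+1}\leq\ell^{-1/3}(\Theta_j+2/T)+O(\ell^{-3}).
\]
Since $\Theta_1=O(\ell^d)$, we obtain $\Theta_J\leq1/T$ for $J=3d+10$. Now \eqref{e.trade} and the first bound in \eqref{e.K} give $\sum_y|\alpha_yf(k,\tau^J,v)|\leq C\ell/T$ for all $k$.

\emph{Step 5: Integration.}
Up to a negligible error, $(U_y^{\pm1}-1)f$ is a polynomial in $U_y$ applied to $\alpha_yf$. One more use of \eqref{e.parts} gives
\begin{equation}\label{e.gradient}
\sum_y\big(|(U_y-1)f|+|(U_y^{-1}-1)f|\big)\leq C\ell/T
\end{equation}
at $(k,\tau^{J+1},v)$, for every $k$. By the Markov property the same holds at $\tau\leq\tau^{J+1}$.

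It suffices to treat $\|k-k'\|_\infty\leq2$. Switch each coordinate from $k_y$ to $k'_y$ independently with probability $t$. The derivative in $t$ of the mean of $f$ is bounded by the mean of the left side of \eqref{e.gradient}. Integrate over $0\leq t\leq1$.
\end{proof}

\subsection{Uniformity in height and slope}

In a real pile the accumulated value $k$ can be much larger than $\ell$. We first shrink it with a gauge. Call $(k,\tau)$ \emph{tame for $v$} if
\[
v-\ell^{3.1}\leq\tau\leq v-6T\qquad\text{and}\qquad\|Kk\|_\infty\leq\ell^{1.6}.
\]
Let $F(v)=f(0,\tau(v),v)$, where $\tau(v)$ is $v-7T$ rounded down to even integers.

\begin{lemma}\label{l.uniform}
\moniker{Uniformity}
\begin{enumerate}[\em (i)]
\item If $(k,\tau)$ is tame for $v$, then $f(k,\tau,v)=F(v)+o(1)$.
\item If $(w,k)$ is a gauge with $k=O(1)$, and $v'=v+w+O(\ell^{1.6})$, then $F(v')=F(v)+o(1)$.
\end{enumerate}
\end{lemma}

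\begin{proof}
(i) Run the walks to time $\tau_1$, the even rounding of $v-5T$, and let $k_1$ be their values. By Hoeffding's inequality and \eqref{e.K}, we have $\|Kk_1\|_\infty\leq2\ell^{1.6}$ with probability $1-o(1)$. Condition on such a $k_1$, and let $m$ be $Hk_1$ rounded to multiples of $N_0$. The gauge $(w,k')=(Wm,\mathsf Dm)$ has $w=Kk_1+O(1)$ and $k'=k_1+O(1)$. By \eqref{e.gauge} and \eqref{e.sandwich},
\[
f(k_1,\tau_1,v)=f(k_1-k',\tau_1-w,v-w)=f(k_1-k',\tau_1-w,v)+o(1).
\]
Run these new walks to time $\tau_2=\tau_1+4\lceil\ell^{1.6}\rceil$. With probability $1-o(1)$ all their values are at most $\ell^{0.81}$ in absolute value. Since $\ell^{1.81}/T\to0$, Lemma~\ref{l.forget} gives $f(k,\tau,v)=f(0,\tau_2,v)+o(1)$. The right side is the same for all tame pairs, one of which is $(0,\tau(v))$.

(ii) The pair $(k,\tau(v)+w)$ is tame for $v'$. So by (i) and \eqref{e.sandwich}, $F(v')=f(k,\tau(v)+w,v+w)+o(1)$. This equals $F(v)+o(1)$ by \eqref{e.gauge}.
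\end{proof}

For a function $\phi$ on $\R^d$, write $r\phi$ for the vector $r_x\phi(\bar x)$. Let $q_A(z)=\frac12z\cdot Az$, and define
\[
p_\ell(A,\delta)=F(rq_A)\qquad\text{for }Q=Q(0,\ell)\text{ and }T=\delta\ell^2 .
\]
Call a quadratic polynomial $\phi$ \emph{moderate} on $Q(z,\ell)$ if $|\nabla\phi(z)|\leq\ell^{1.5}$ and $8T\leq r\phi\leq\ell^3$ on $Q^+$.

\begin{lemma}\label{l.affine}
If $\phi$ is moderate with Hessian $A$, then $F(r\phi)=p_\ell(A,\delta)+o(1)$. Moreover, for the flips of the actual network,
\[
\PP(\dist_Q(r\phi)\leq T/2)-o(1)\leq p_\ell(A,\delta)\leq\PP(\dist_Q(r\phi)\leq3T)+o(1).
\]
\end{lemma}

\begin{proof}
We may take $z=0$. Because the network is centered, the translation invariant vector $L(r\bar x_i)$ is orthogonal to $\pi$. So there is a rational translation invariant $\chi_i$ with $L(r\bar x_i+\chi_i)=0$. Thus $(w,0)$ is a gauge for $w=a_0r+\sum_ia_i(r\bar x_i+\chi_i)$, whenever the $a_i$ are multiples of a suitable fixed integer. We can choose them so that $r\phi=rq_A+w+O(\ell^{1.5})$, and Lemma~\ref{l.uniform}(ii) gives the first claim. The second follows from \eqref{e.sandwich}, since $(0,0)$ is tame for $r\phi$.
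\end{proof}

\section{Attainable Hessians}
\label{s.hessians}

\begin{definition}
(Attainable Hessian)
A symmetric matrix $A$ is \emph{attainable} if $\limsup_{\ell\to\infty}p_\ell(A,\delta)=1$ for every $0<\delta\leq1$. Let $\Gamma$ be the closure of the set of $A'$ such that $A'\leq A$ for some attainable $A$.
\end{definition}

Here matrices are ordered as quadratic forms. From now on all probabilities refer to the actual network.

\subsection{Attainable Hessians occur at every large scale}

The minimum of complete functions is complete. As in \cite{PS13}, we use this to glue local solutions. To get around the places where no local solution exists we use Lipschitz percolation \cite{DDGHS10}, which was applied to pinned interfaces in \cite{DDS11}.

\begin{lemma}\label{l.glue}
\moniker{Gluing}
There are $\eta>0$ and $C_1<\infty$ such that the following holds for each $B>1$ and all large $\ell$. Suppose that $\ell^{-0.1}\leq\delta\leq1$, that $p_\ell(A,\delta)\geq1-\eta$, and that $\ell^{1.1}\leq\ell'\leq\ell^{1.4}$. Let $\phi$ be a quadratic polynomial with Hessian $A-C_1\delta I$ and $\ell'^2/B\leq\phi\leq B\ell'^2$ on $Q(z_0,2\ell')$. Then
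\[
\PP\big(\dist_{Q(z_0,\ell')}(r\phi)>\tfrac12\ell'^{\,1.9}\big)\leq1/\ell'.
\]
\end{lemma}

\begin{proof}
Let $T=\delta\ell^2$, $C_2=11/\min r$ and $J=\lceil\log^2\ell'\rceil$. Let $z$ range over a grid of spacing $\lfloor\ell/d\rfloor$ in $Q(z_0,\ell'+\ell)$. For $0\leq j\leq J$ put
\[
\phi_{z,j}=\phi+\tfrac12C_1\delta|\cdot-z|^2+C_2jT .
\]
This polynomial has Hessian $A$ and is moderate on $Q(z,\ell)$. Call $(z,j)$ \emph{good} if $\dist_{Q(z,\ell)}(r\phi_{z,j})\leq3T$.

Let $\tau=\tau(r\phi_{z,j})$. By Hoeffding's inequality, the pair $(S(\tau),\tau)$ is tame for $r\phi_{z,j}$ for all $z$ and $j$, except with probability smaller than any power of $1/\ell$. Call $(z,j)$ \emph{bad} if this pair is tame but $(z,j)$ is not good. By the choice of $C_2$, the flips up to time $\tau$ determine which of $(z,0),\dots,(z,j-1)$ are bad. Given those flips, $(z,j)$ is bad with probability at most $2\eta$, by Lemmas~\ref{l.uniform}(i) and~\ref{l.affine}. Columns with disjoint $Q(z,\ell)^+$ are independent. Hence any $i$ given pairs are all bad with probability at most $(2\eta)^{ci}$, where $c$ depends only on $d$.

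Consider paths that start at level $j=0$ and take two kinds of steps. From a bad $(z,j)$ a path may go up to $(z,j+1)$. From any $(z,j)$ with $j\geq1$ it may go down to $(z',j-1)$, where $z'$ is a grid neighbor of $z$. If level $J$ can be reached, it can be reached by a self-avoiding path with $i\geq J$ up steps and $i-J$ down steps. The probability of this is at most
\[
C\ell'^{\,d}\sum_{i\geq J}(2d+1)^{2i}(2\eta)^{ci},
\]
which is $o(1/\ell')$ for small $\eta$. Otherwise, let $j(z)$ be the highest level reached above $z$. Then $(z,j(z))$ is not bad, and $|j(z)-j(z')|\leq1$ for neighbors $z,z'$.

So with probability at least $1-1/\ell'$, for every $z$ there is a function $b_z$ that is complete on $Q(z,\ell)$ and within $3T$ of $r\phi_{z,j(z)}$. Set
\[
b(x)=\min\{b_z(x):x\in Q(z,\ell)\}.
\]
Let $x\in Q(z_0,\ell')$, and let $z$ attain the minimum at $x$. We claim that $b(y)\leq b_z(y)$ for each $y$ within message range of $x$. This is clear if $y\in Q(z,\ell)$. If not, choose $z'$ with $|\bar y-z'|\leq\ell/2$. Since $|j(z)-j(z')|\leq C$,
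\[
b_z(y)-b_{z'}(y)\geq r_y\big(\tfrac38C_1-CC_2\big)T-6T,
\]
which is positive for large $C_1$. This proves the claim. By monotonicity, $\NN(b)_x\leq\NN(b_z)_x\leq b(x)$. Thus $b$ is complete on $Q(z_0,\ell')$, and $|b-r\phi|\leq CJ\ell^2\leq\frac12\ell'^{\,1.9}$.
\end{proof}

\begin{lemma}\label{l.exist}
\moniker{Existence}
Let $A$ be attainable, and fix $\delta>0$ and $B>1$. For all large $\ell$, every quadratic polynomial $\phi$ with Hessian $A$ and $\ell^2/B\leq\phi\leq B\ell^2$ on $Q(z,2\ell)$ satisfies
\[
\PP\big(\dist_{Q(z,\ell)}(r\phi)>\delta\ell^2\big)\leq1/\ell .
\]
\end{lemma}

\begin{proof}
Take $\delta_0$ small, and then $\ell_0$ large with $p_{\ell_0}(A,\delta_0)\geq1-\eta$. Any $\ell\geq\ell_0^{10}$ is the last term of a sequence $\ell_0,\ell_1,\dots,\ell_t$ with $\ell_i^{1.1}\leq\ell_{i+1}\leq\ell_i^{1.4}$. Put $\delta_i=\ell_i^{-0.1}$ for $i\geq1$, so that $\sum_i\delta_i\leq2\delta_0$. Put $A_0=A$ and $A_{i+1}=A_i-C_1\delta_iI$.

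We claim that $p_{\ell_i}(A_i,\delta_i)\geq1-\eta$ for all $i$. For the inductive step, apply Lemma~\ref{l.glue} to $q_{A_{i+1}}+C\ell_{i+1}^2$, and then use Lemma~\ref{l.affine} at scale $\ell_{i+1}$. At the last step apply Lemma~\ref{l.glue} instead to $\phi-q_{A-A_t}(\cdot-z)$. This polynomial is within $C\delta_0\ell^2$ of $\phi$ on $Q(z,2\ell)$.
\end{proof}

\subsection{Other Hessians do not occur}

The odometer can select its height and slope in response to the flips, so one improbable event is not enough to rule out a Hessian. We compare the number of possible choices with the number of independent cubes in which each must succeed. We use two classical facts about $W^{2,p}$ on a cube, for $p>d$. Its elements have second order Taylor expansions almost everywhere \cite{CZ61}. Its unit ball has an $\eps$-net in the uniform norm of size $\exp(C\eps^{-d/2})$ \cite{BS67}.

\begin{lemma}\label{l.nonexist}
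\moniker{Nonexistence}
Let $v\in\mathcal V$ be a subsequential limit in law of the rescaled odometer. Almost surely, $D^2v$ is attainable at almost every point of $\{v>0\}$.
\end{lemma}

\begin{proof}
Suppose that $A$ is not attainable, so that $p_\ell(A,\delta)\leq1-2\eta_0$ for some $\delta,\eta_0>0$ and all large $\ell$. Let $\delta'$ be a small multiple of $\delta$, and let $Q_0\subset\Omega\setminus\{0\}$ be a closed cube. By a countable covering, it suffices to show that
\[
\{z\in Q_0: v(z)>0,\ |D^2v(z)-A|<\delta'\}
\]
is almost surely null. Suppose it is not.

Divide $Q_0$ into $\nu\asymp\kappa^{-d}$ cubical cells of radius $\kappa$. Given $\theta>0$ and an integer $m\geq2$, call a cell \emph{flat} if on that cell $v\geq\theta$ and $v$ is within $\delta'(\kappa/m)^2$ of a quadratic polynomial whose Hessian is within $\delta'$ of $A$. By Taylor expansion and Fatou's lemma, there is a $\theta>0$ with the following property. For each $m$ and all sufficiently small $\kappa$, at least $\theta\nu$ cells are flat with probability at least $\theta$.

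The restrictions of $\mathcal V$ to $Q_0$ have a $\kappa^2$-net of size $e^{C\nu}$. Fix a net point and a cell. The polynomials as above that lie within $2\kappa^2$ of the net point on this cell have a $\delta'(\kappa/m)^2$-net of size $m^C$. So there is a deterministic list of at most $m^{C\nu}$ \emph{patterns}, each consisting of at least $\theta\nu$ cells and a polynomial on each, such that the following holds. With probability at least $\theta$, the function $v$ matches some pattern with error less than $3\delta'(\kappa/m)^2$. We may assume that the polynomials exceed $\theta/2$ on their cells. Matching is an open condition, so for large $n$ in the subsequence the rescaled odometer matches some pattern with probability at least $\theta/2$.

Now fix a pattern. After dilation by $R$, each of its cells contains $m^d$ disjoint sets $Q(z,\ell)^+$ with $\ell=\lfloor\kappa R/2m\rfloor$. The odometer is complete on each $Q(z,\ell)$. If $\delta'/\delta$ is small enough, a match forces $\dist_{Q(z,\ell)}(r\phi_z)\leq\delta\ell^2/2$ for a moderate $\phi_z$ with Hessian exactly $A$, determined by the pattern. These events are independent. By Lemma~\ref{l.affine} each has probability at most $1-\eta_0$ for large $n$. Hence
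\[
\theta/2\leq\big(m^C(1-\eta_0)^{\theta m^d}\big)^\nu .
\]
This is false if we take $m$ large and then $\kappa$ small.
\end{proof}

\section{Scaling limit and universality}
\label{s.proofs}

We use the maximum principle of Aleksandrov and Bony \cite{Bon67}, \cite[\textsection9.1]{GT01} in the following form. Let $U$ be bounded and open, and let $\zeta\in C(\bar U)\cap W^{2,p}_{\rm loc}(U)$ with $p>d$. If $\max_{\bar U}\zeta>\max_{\partial U}\zeta$, then $D^2\zeta\leq0$ on a subset of $U$ of positive measure.

\subsection{Bounded domains}

\begin{proof}[Proof of Theorem~\ref{t.limit} for bounded $\Omega$]
Let $v\in\mathcal V$ be a subsequential limit in law. We show that $v$ is almost surely the minimum in \eqref{e.obstacle}. That minimum is deterministic, so convergence in probability follows.

First we check that $D^2v\in\Gamma$ almost everywhere. On $\{v>0\}$ this is Lemma~\ref{l.nonexist}. On $\{v=0\}$ we have $D^2v=0$ almost everywhere, so we must show that $0\in\Gamma$ if $v$ vanishes somewhere in $\Omega$. In that case there is a ball $B(z,t)\subset\{v>0\}$, with closure in $\Omega\setminus\{0\}$, that has a zero of $v$ on its boundary. The gradient of $v$ vanishes at this zero, because $v$ is nonnegative and $C^1$. So for each $\eps>0$ the function $\eps(t^2-|\cdot-z|^2)-v$ is positive somewhere in the ball and nonpositive on its boundary. Thus $D^2v\geq-2\eps I$ on a subset of the ball of positive measure. Hence $-2\eps I\in\Gamma$ for all $\eps>0$, and $0\in\Gamma$.

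Next let $\phi$ be a quadratic polynomial with attainable Hessian. Let $Q_0\subset\Omega\setminus\{0\}$ be a closed cube such that $\phi>0$ on the concentric cube of twice the size. By Lemmas~\ref{l.exist} and~\ref{l.leastaction}, it has probability zero that $v<\phi$ on $\partial Q_0$ while $v>\phi$ somewhere in $Q_0$. These conditions are open in $\phi$ and $Q_0$, so almost surely they hold for no such pair. It follows that
\begin{equation}\label{e.maximal}
D^2v(z)+\eps I\notin\Gamma\quad\text{for all $\eps>0$ and almost every $z$ with $v(z)>0$.}
\end{equation}
Indeed, suppose that $v$ has a second order expansion at $z$ and that $A\geq D^2v(z)+\frac\eps2I$ is attainable. The polynomial with Hessian $A$ tangent to $v$ at $z$, lowered slightly, would give such a pair on a small cube.

Finally, let $w$ be any function in the class \eqref{e.obstacle}, and suppose that $v>w$ somewhere. The difference $v-w$ lies in $W^{2,p}_{\rm loc}(\Omega)$. For small $t>0$, the set $U=\{v-w>t\}$ is nonempty and has closure in $\Omega$. Apply the maximum principle on $U$ to $v-w+\frac\eps2|z|^2$ with $\eps$ small. We find that $D^2v+\eps I\leq D^2w$ on a subset of $\{v>0\}$ of positive measure, contradicting \eqref{e.maximal}.
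\end{proof}

\subsection{Removing the sink}

\begin{proof}[Proof of Theorem~\ref{t.limit} for $\Omega=\R^d$]
By hypothesis there is an attainable $A\geq4\eps I$ for some $\eps>0$. For $t$ large and $\theta>0$, let
\[
\phi(z)=\eps(|z|-tR)^2+\theta R^2 .
\]
On $\{|z|\geq R\}$ we have $c|z|^2\leq\phi\leq C|z|^2$ and $-CI\leq D^2\phi\leq2\eps I$, with constants depending on $t$ and $\theta$. Run a legal execution that eventually processes every waiting letter, choosing each move from the flips seen so far. We claim that with probability tending to $1$, it satisfies $u\leq r\phi$ on $\{|\bar x|\geq R\}$ at all times. Consider the moment just before this would first fail, at a letter $x$.

Suppose that $|\bar x|\leq2R$. Lemma~\ref{l.compact}(i) for the ball of radius $3$ gives
\[
\eps(t-2)^2\leq\eps(t-3)^2+C+o(1),
\]
where $C$ does not depend on $t$ or $\theta$. This is false for $t$ larger than some $t_0$.

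Suppose instead that $2^jR<|\bar x|\leq2^{j+1}R$ with $j\geq1$. Let $\ell=\lfloor c_12^jR\rfloor$, and cover this shell by a bounded number of balls of radius $c_2\ell$ centered at lattice points $z$. Put
\[
\phi_z(y)=\phi(z)+\nabla\phi(z)\cdot(y-z)+q_A(y-z)-\tfrac12\eps\ell^2 .
\]
If $c_1$ and $c_2$ are small, then $\phi_z\asymp\ell^2$ on $Q(z,2\ell)$. Also $\phi_z\geq\phi+\frac12\eps\ell^2$ on $\partial Q(z,\ell)$, and $\phi_z\leq\phi-\frac14\eps\ell^2$ within distance $c_2\ell$ of $z$. Apply Lemma~\ref{l.exist} with a small $\delta$. It supplies complete functions within $\delta\ell^2$ of all the $r\phi_z$, except with probability $\sum_jC/(2^jR)=o(1)$. By Lemma~\ref{l.leastaction}, $u_x$ is then less than $r_x\phi(\bar x)-1$, a contradiction. This proves the claim.

By the claim and Lemma~\ref{l.compact}(i), the execution processes each letter finitely often. Its limit leaves no letters waiting, so by least action it is the odometer. Since $\theta$ is arbitrary, the odometer is $o(R^2)$ in probability on the boundary of the ball of radius $tR$. By Lemma~\ref{l.compact}(ii), its subsequential limits lie in the set $\mathcal V$ for the ball of radius $t$. The proof for bounded domains now identifies them with the minimum \eqref{e.obstacle} for that ball. This holds for every $t>t_0$. So the limit vanishes outside the ball of radius $t_0$, and is the minimum in \eqref{e.obstacle} for $\R^d$.
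\end{proof}

\subsection{Noise}

It remains to show that in a noisy network, adding a harmonic quadratic to the odometer is nearly a gauge. A related surjectivity phenomenon for the sandpile appears in \cite{SV09}.

\begin{lemma}\label{l.harmonic}
Suppose that the network is noisy and that $\tr(\Sigma B)=0$. Then there is a polynomial function $m$ on the coins with $\mathsf Dm=0$ and $Wm=rq_B+O(1+|\bar x|)$.
\end{lemma}

\begin{proof}
On polynomials, the shift by $z$ acts as $e^{z\cdot\partial}$. So our convolution operators act as elements of the unique factorization domain $\mathcal R=\R[[\partial_1,\dots,\partial_d]]$. The lowest order term of $\mathsf D$ is a nonzero multiple of $\Delta_\Sigma$. A definite quadratic form in $d\geq2$ variables has no real linear factor, so $\mathsf D$ is prime in $\mathcal R$.

Restrict $g$ and $W$ to the type of coin in Definition~\ref{d.noisy}. If $\mathsf D$ divided every entry of $W$, then we would have $g=L\,(W/\mathsf D)$ over $\mathcal R$. Transposing, every polynomial $h$ with $h^TL=0$ would have $h^Tg=0$, contrary to assumption. So some entry $W_a$ is not divisible by $\mathsf D$, and multiplication by $W_a$ is injective on $\mathcal R/(\mathsf D)$.

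The ring $\mathcal R$ is the algebraic dual of the space of polynomials. So $\mathcal R/(\mathsf D)$ is the dual of the space $\mathcal H$ of polynomials killed by $\mathsf D$. A linear map with injective transpose is surjective, so $W_a$ maps $\mathcal H$ onto $\mathcal H$. Since $q_B\in\mathcal H$, there is an $m\in\mathcal H$ with $W_am=r_aq_B$.

Now $LWm=g\mathsf Dm=0$. So the top degree part of $Wm$ is killed by $\hat L(0)$, and is therefore $r$ times a scalar polynomial. Looking at the entry $a$ shows that this polynomial is $q_B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.universal}]
Let $\tr(\Sigma B)=0$, and round the function $m$ of Lemma~\ref{l.harmonic} to multiples of $N_0$. This gives a gauge $(w,k)$ with $k=O(1)$ and $w=rq_B+O(\ell)$ on $Q(0,\ell)^+$. By Lemma~\ref{l.uniform}(ii),
\[
p_\ell(A+B,\delta)=p_\ell(A,\delta)+o(1).
\]
So attainability of $A$ depends only on $\tr(\Sigma A)$, and $\Gamma=\{\tr(\Sigma A)\leq\rho\}$ for some $\rho\in[-\infty,\infty]$. By \eqref{e.obstacle} and \eqref{e.maximal}, we have $\Delta_\Sigma v=\rho$ almost everywhere on $\{v>0\}$. In particular $\rho$ is finite, and
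\[
\Delta_\Sigma v+\delta_0=\rho1_{\{v>0\}} .
\]

If $\rho>0$, then $\Gamma$ contains a positive definite matrix and we may take $\Omega=\R^d$. In the coordinates $\Sigma^{-1/2}z$, the problem \eqref{e.obstacle} is the classical obstacle problem with a point source. Its solution is radial and is positive exactly on a ball. Integrating the last display shows that $\{v>0\}$ has volume $1/\rho$.
\end{proof}

\section{Concluding Remarks}

Three questions are left open by these results.

\subsection{The visited set}
Our theorems describe the odometer at order $n^{2/d}$ and the mass at order $n$. They do not exclude a vanishing fraction of the mass traveling beyond the ellipsoid. For which noisy networks does the set of visited sites converge to the ellipsoid as well?

\subsection{The density}
Theorem~\ref{t.universal} shows that one density $\rho$ governs both a free pile and a pile that spills over the boundary of its domain. We have not compared $\rho$ with the stationary density of the driven network, or with the threshold for fixation of a random initial state. It would also be useful to have a local criterion for $\rho>0$.

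\subsection{Networks without noise}
A rotor network has a linear limit equation although it has no coins, so noise is sufficient for a linear limit but not necessary. Can one decide from the processors of a deterministic network whether $\Gamma$ is a half-space? Which sets $\Gamma$ occur?

\begin{thebibliography}{DDGHS10}

\bibitem[BS67]{BS67} M.~Sh. Birman and M.~Z. Solomyak, Piecewise-polynomial approximations of functions of the classes $W_p^\alpha$, \emph{Mat. Sb.} 73 (1967).

\bibitem[BL16]{BL16} B. Bond and L. Levine, Abelian networks I. Foundations and examples, \emph{SIAM J. Discrete Math.} 30 (2016).

\bibitem[Bon67]{Bon67} J.-M. Bony, Principe du maximum dans les espaces de Sobolev, \emph{C. R. Acad. Sci. Paris} 265 (1967).

\bibitem[Bou21]{Bou21} A. Bou-Rabee, Convergence of the random Abelian sandpile, \emph{Ann. Probab.} 49 (2021).

\bibitem[CZ61]{CZ61} A.~P. Calder\'on and A. Zygmund, Local properties of solutions of elliptic partial differential equations, \emph{Studia Math.} 20 (1961).

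\bibitem[Dha99a]{Dha99a} D. Dhar, The abelian sandpile and related models, \emph{Physica A} 263 (1999).

\bibitem[Dha99b]{Dha99b} D. Dhar, Some results and a conjecture for Manna's stochastic sandpile model, \emph{Physica A} 270 (1999).

\bibitem[DRSV95]{DRSV95} D. Dhar, P. Ruelle, S. Sen and D.-N. Verma, Algebraic aspects of abelian sandpile models, \emph{J. Phys. A} 28 (1995).

\bibitem[DDGHS10]{DDGHS10} N. Dirr, P.~W. Dondl, G.~R. Grimmett, A.~E. Holroyd and M. Scheutzow, Lipschitz percolation, \emph{Electron. Commun. Probab.} 15 (2010).

\bibitem[DDS11]{DDS11} N. Dirr, P.~W. Dondl and M. Scheutzow, Pinning of interfaces in random media, \emph{Interfaces Free Bound.} 13 (2011).

\bibitem[For25]{For25} N. Forien, A new proof of superadditivity and of the density conjecture for activated random walks on the line, arXiv:2502.02579.

\bibitem[GT01]{GT01} D. Gilbarg and N.~S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

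\bibitem[HL17]{HL17} D. Hexner and D. Levine, Noise, diffusion, and hyperuniformity, \emph{Phys. Rev. Lett.} 118 (2017).

\bibitem[HJJ24]{HJJ24} C. Hoffman, T. Johnson and M. Junge, The density conjecture for activated random walk, arXiv:2406.01731.

\bibitem[HLW19]{HLW19} A.~E. Holroyd, L. Levine and P. Winkler, Abelian logic gates, \emph{Combin. Probab. Comput.} 28 (2019).

\bibitem[LBG92]{LBG92} G.~F. Lawler, M. Bramson and D. Griffeath, Internal diffusion limited aggregation, \emph{Ann. Probab.} 20 (1992).

\bibitem[LPS17]{LPS17} L. Levine, W. Pegden and C.~K. Smart, The Apollonian structure of integer superharmonic matrices, \emph{Ann. of Math.} 186 (2017).

\bibitem[LP09]{LP09} L. Levine and Y. Peres, Strong spherical asymptotics for rotor-router aggregation and the divisible sandpile, \emph{Potential Anal.} 30 (2009).

\bibitem[LS24]{LS24} L. Levine and V. Silvestri, Universality conjectures for activated random walk, \emph{Probab. Surv.} 21 (2024).

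\bibitem[PS13]{PS13} W. Pegden and C.~K. Smart, Convergence of the Abelian sandpile, \emph{Duke Math. J.} 162 (2013).

\bibitem[SV09]{SV09} K. Schmidt and E. Verbitskiy, Abelian sandpiles and the harmonic model, \emph{Comm. Math. Phys.} 292 (2009).

\bibitem[ST18]{ST18} A. Stauffer and L. Taggi, Critical density of activated random walks on transitive graphs, \emph{Ann. Probab.} 46 (2018).

\end{thebibliography}

\end{document}
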